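\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Local Rigidity of Higher Rank Locally Symmetric Spaces\\ among Metrics without Conjugate Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

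\begin{document}
\maketitle

\begin{abstract}
Let $(M,g_0)$ be a closed manifold covered by an irreducible symmetric space of noncompact type and rank $k\ge2$. We prove that every metric without conjugate points which is close enough to $g_0$ in a suitable $C^N$ norm is homothetic to $g_0$. This settles the local form of the question whether the Gromov--Eberlein rigidity theorem extends from nonpositive curvature to metrics without conjugate points; the global form remains open. The proof regards the restrictions of a metric to the flats of $g_0$ as a stationary ergodic family of metrics on $\R^k$, and shows that the absence of conjugate points makes the curvature of this family much smaller than the perturbation.

We also prove the non-perturbative Euclidean counterpart: a stationary ergodic Riemannian metric on $\R^k$ without conjugate points is flat. For periodic metrics this is the theorem of Hopf and of Burago and Ivanov.
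\end{abstract}

\section{Introduction}

A Riemannian torus without conjugate points is flat. This was proved by Hopf~\cite{Hopf} in dimension two and by Burago and Ivanov~\cite{BI} in general. Under the stronger hypothesis of nonpositive curvature there is a second theorem of this kind, due to Gromov and Eberlein~\cite{BGS,Eb}: on a closed manifold covered by an irreducible symmetric space of noncompact type and rank at least two, every nonpositively curved metric is homothetic to the locally symmetric one. In both situations the rigidity comes from the presence of flats through every geodesic. This leads to the following question.

\medskip
\noindent{\it Does the Gromov--Eberlein theorem hold for metrics without conjugate points?}
\medskip

To our knowledge, the answer was unknown even for small perturbations of the symmetric metric $g_0$. One difficulty is that a metric without conjugate points has no convexity properties. Another is that a typical flat of $M$ is a dense copy of $\R^k$ and not a torus. The restriction of a perturbation to such a flat is not periodic, so there is no compact cell over which to average.

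For the second difficulty we use the idea on which Pozza and Sorrentino~\cite{PS} base their homogenization theorem and their stable-like norm: an ergodic action of an abelian group on a probability space can do the work of a fundamental cell. Here the probability space is the space of flats of $M$, and the group $\R^k$ acts by sliding each flat along itself. Every metric on $M$ then induces a stationary ergodic family of metrics on $\R^k$.

\medskip
\noindent{\bf Outline of the Main Theorem.} {\it Up to diffeomorphisms and scaling, $g_0$ is an isolated point in the space of metrics without conjugate points on $M$.}
\medskip

The precise statement is in Section~\ref{sec:main}. A few comments:
\begin{itemize}
\item The theorem is local. It requires closeness in $C^N$ for a large $N$, and it does not answer the question for metrics far from $g_0$. It does cover deformations of any length (Corollary~\ref{cor:path}).
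\item The rank assumption is necessary, since in rank one all nearby metrics are negatively curved. We do not treat reducible symmetric spaces.
\item Write $g=g_0+h$ and let $\eps$ be the size of $h$. If $g$ has no conjugate points, the linearized curvature of the flats has integral $O(\eps)$, in mean square, along geodesic segments of length $\eps^{-1/4}$. By stationarity, this forces the curvature itself to be of order $\eps^{1+\delta}$. A linear estimate then gives $\eps\le C\eps^{1+\delta'}$.
\item The linear estimate rests on a cell problem for the stationary family. Its effective coefficient is the mean of $h$, which is the first order counterpart of the stable-like norm of~\cite{PS}. The norm itself is used in Appendix~\ref{app:hopf}, where we extend the Burago--Ivanov theorem to stationary ergodic metrics with no smallness assumption.
\end{itemize}

\subsection{Comparison with previous literature}

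The problem of extending rigidity theorems from nonpositive curvature to metrics without conjugate points is surveyed in~\cite[Section~7]{BM}. The rank rigidity theorem of Ballmann~\cite{Ba} and Burns--Spatzier~\cite{BS} was extended by Watkins~\cite{Wa} to manifolds without focal points, where distance functions are still convex enough. This is the closest result that we know. For metrics without conjugate points, Croke and Schroeder~\cite{CS} and Ivanov and Kapovitch~\cite{IK} obtained algebraic restrictions on the fundamental group. Ruggiero~\cite{Ru} proved that the $C^2$ interior of this class consists of Anosov metrics. Hence \emph{some} small perturbations of $g_0$ have conjugate points; we show that all nontrivial ones do. The class is larger than that of nonpositive curvature even topologically, by a recent three-dimensional example~\cite{OAI}.

Several tools come from elsewhere. Integrating the Riccati equation is the method of Hopf and Green~\cite{Hopf,Gr}. Combining a superlinear estimate with a linear one by interpolation is the scheme used for boundary and marked length spectrum rigidity by Croke, Dairbekov and Sharafutdinov~\cite{CDS} and by Guillarmou and Lefeuvre~\cite{GL}. The linear problem uses the cocycle rigidity theorem of Katok and Spatzier~\cite{KS} and an inequality of Paternain, Salo and Uhlmann~\cite{PSU}. Appendix~\ref{app:hopf} adapts the averaging argument of~\cite{BI}.

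\subsection{Organization of the article}

\begin{itemize}
\item Section~\ref{sec:setting} introduces the symmetric space and the stationary family, and states the Main Theorem.
\item Section~\ref{sec:curv} derives the superlinear estimate from the absence of conjugate points.
\item Section~\ref{sec:lin} solves the linearized problem.
\item Section~\ref{sec:proof} proves the Main Theorem.
\item Appendix~\ref{app:hopf} treats stationary ergodic metrics on $\R^k$, and Appendix~\ref{app:aux} contains two auxiliary lemmas.
\end{itemize}

\section{Setting and Main Result}\label{sec:setting}

\subsection{The Ambient Space}

Let $X=G/K$ be an irreducible symmetric space of noncompact type, of rank $k\ge2$ and dimension $n$; then $n\ge5$. Here $G$ is the identity component of the isometry group, and its Lie algebra $\fk\oplus\fp$ is simple. We identify $\fp$ with the tangent space at the base point and fix a maximal abelian subspace $\fa\subset\fp$. For a positive restricted root $\alpha$, let $\fp_\alpha\subset\fp$ and $\fk_\alpha\subset\fk$ be the root spaces and $m_\alpha$ their dimension. Put
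\[
J(H)=\prod_{\alpha>0}\alpha(H)^{m_\alpha},\qquad H\in\fa .
\]
A vector $w\in\fp$ is \emph{regular} if it lies in only one maximal abelian subspace, denoted by $\fa_w$. For $H\in\fa$ this means $J(H)\neq0$. The non-regular vectors form a closed set of codimension at least two in $\fp$. We refer to~\cite{He} for this structure theory.

By Chevalley's theorems there are homogeneous $K$-invariant polynomials $p_1,\dots,p_k$ on $\fp$, of degrees $d_1,\dots,d_k$, such that
\begin{equation}\label{eq:chev}
\nabla p_1(w),\dots,\nabla p_k(w)\ \text{ is a basis of $\fa_w$, for every regular $w$.}
\end{equation}
By continuity, $\nabla p_i(H)\in\fa$ for every $H\in\fa$.

Every closed manifold covered by $X$ has a finite cover of the form $\Gamma\backslash X$, with $\Gamma\subset G$ a torsion-free cocompact lattice. Except in the Main Theorem, its corollary and Lemma~\ref{lem:gauge}, we assume that $M=\Gamma\backslash X$. Unless otherwise indicated, norms, covariant derivatives, traces and divergences refer to the locally symmetric metric $g_0$.

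\subsection{The Probability Space}

Let $\Omega=\Gamma\backslash G$, with its invariant probability measure $\Pb$. Then $TM=\Omega\times_K\fp$, and we write $\omega w$ for the tangent vector represented by $(\omega,w)$. Let $\partial_w$ be the derivative on $\Omega$ along $\omega\mapsto\omega\exp(tw)$. Moore's theorem~\cite{Mo} states that this flow is ergodic for every $w\in\fp\setminus\{0\}$. The Liouville measure $\mu_0$ of $g_0$ on $TM$ satisfies, for a constant $c_0>0$,
\begin{equation}\label{eq:polar}
\int_{TM}F\,d\mu_0=c_0\int_\fa\int_\Omega F(\omega H)\,|J(H)|\,d\Pb\,dH .
\end{equation}

The abelian group $\fa\simeq\R^k$ acts on $\Omega$ by $\tau_c\,\omega=\omega\exp c$. Each $\omega$ determines a flat $F_\omega:\fa\to M$, $F_\omega(c)=(\tau_c\omega)K$. For a symmetric $2$-tensor $h$ on $M$ set
\[
h_{ab}(\omega)=h(\omega a,\omega b),\qquad a,b\in\fa .
\]
The pull-back of $g_0+h$ by $F_\omega$ is, at the point $c$, the form $\ip ab+h_{ab}(\tau_c\omega)$. These pull-backs are a stationary ergodic family of metrics on $\R^k$ in the sense of~\cite[Appendix~B]{PS}. Derivatives of $h_{ab}$ along $\fa$ are components of covariant derivatives of $h$. The linearized curvature of the family is $-\frac12\cK_{ab}h$, where
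\[
\cK_{ab}h=\partial_a^2h_{bb}+\partial_b^2h_{aa}-2\partial_a\partial_bh_{ab}.
\]

Fourier series are replaced by the spectral theorem for $\tau$. It provides a finite measure $\sigma$ on $\fa$ and a measurable family $\hat h(\xi)$ of $\ell^2$-valued symmetric bilinear forms on $\fa$ such that
\begin{equation}\label{eq:spec}
\Big\|\sum_j\varphi_j(-i\partial)\,h_{a_jb_j}\Big\|^2_{L^2(\Omega)}=\int_\fa\Big|\sum_j\varphi_j(\xi)\,\hat h(\xi)(a_j,b_j)\Big|^2d\sigma(\xi)
\end{equation}
for finite families of multipliers $\varphi_j$. We call the sum on the right the \emph{transform} of the sum on the left. For instance, the transform of $\cK_{ab}h$ is $-\hat h(\xi)(H_{ab}(\xi),H_{ab}(\xi))$, where
\[
H_{ab}(\xi)=\ip\xi a\,b-\ip\xi b\,a\in\xi^\perp .
\]

\subsection{The Main Theorem}\label{sec:main}

We call $g$ \emph{homothetic} to $g_0$ if $g=\lambda\phi^*g_0$ for a constant $\lambda>0$ and a diffeomorphism $\phi$.

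\begin{main}
Let $(M,g_0)$ be a closed Riemannian manifold whose universal cover is an irreducible symmetric space of noncompact type and rank at least two. There are $N_0\in\mathbb N$ and $\delta>0$ such that every smooth metric $g$ on $M$ without conjugate points and with $\|g-g_0\|_{C^{N_0}}<\delta$ is homothetic to $g_0$.
\end{main}

\begin{cor}\label{cor:path}
In the space of smooth metrics without conjugate points on $M$, with the $C^\infty$ topology, the connected component of $g_0$ consists of metrics homothetic to $g_0$.
\end{cor}

\section{The Curvature of the Stationary Family}\label{sec:curv}

We first define the operator to be estimated. Let $d=\max_id_i$ and, for $H,\xi\in\fa$,
\[
Q(H,\xi)=J(H)\sum_{i=1}^k|H|^{2(d-d_i)}\ip{\nabla p_i(H)}{\xi}^2 .
\]
By \eqref{eq:chev},
\begin{equation}\label{eq:Q}
Q(H,\xi)\neq0\qquad\text{if $H$ is regular and $\xi\ne0$.}
\end{equation}
For $a,b\in\fa$, let $D_{ab}h$ be the function on $\Omega$ with transform
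\[
\hat D_{ab}(\xi)=Q(H_{ab}(\xi),\xi)\,\hat h(\xi)(H_{ab}(\xi),H_{ab}(\xi)).
\]
Thus $D_{ab}$ is a homogeneous differential operator along $\fa$, of order $m=\deg J+2d+2$. We set
\[
\|Dh\|^2=\int_{|a|,|b|\le1}\|D_{ab}h\|_{L^2(\Omega)}^2\,da\,db .
\]

\begin{theo}\label{th:super}
There are $\eps_0,C>0$ with the following property. If $g=g_0+h$ has no conjugate points, $\|h\|_{C^{18m}}\le1$ and $\eps:=\|h\|_{C^3}\le\eps_0$, then
\[
\|Dh\|\le C\eps^{17/16}.
\]
\end{theo}

In the rest of this section $h\neq0$ satisfies these assumptions and $\eps_0$ is small. The constants $C,c>0$, and those implicit in $O(\cdot)$, depend only on $(M,g_0)$.

\subsection{The Riccati Equation}

Fix $i$ and let $e=\nabla p_i$. This is a $K$-equivariant polynomial map, so it defines a $g_0$-parallel fibre map $e:TM\to TM$. Define $\rho:TM\to\R$ by
\[
\rho(w)=-\tfrac12\big(\nabla^2_{e,e}h(w,w)+\nabla^2_{w,w}h(e,e)-2\nabla^2_{w,e}h(w,e)\big),\qquad e=e(w).
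\]
Then $\rho(\omega H)=-\frac12\cK_{H,e(H)}h(\omega)$, and $\rho$ has $C^1$ norm $O(\eps)$ on bounded subsets of $TM$.

Let $\phi_t$ and $\mu$ be the geodesic flow and the Liouville measure of $g$ on $TM$. The set $\cB=\{|w|_g\le2\}$ is invariant and has finite measure.

\begin{lem}\label{lem:rho}
On $\cB$ we have $g(R^g(e,w)w,e)=\rho(w)+O(\eps^2)$. Moreover $\int_\cB\rho\,d\mu=O(\eps^2)$.
\end{lem}

\begin{proof}
The vectors $w$ and $e(w)$ are tangent to a common flat $F_\omega$. It is totally geodesic for $g_0$, so its second fundamental form for $g$ is $O(\eps)$. By the Gauss equation, $g(R^g(e,w)w,e)$ differs by $O(\eps^2)$ from the same expression for the induced metric $F_\omega^*g$. The coordinate formula for the curvature of $F_\omega^*g$ gives the first claim.

For each $H$, the function $\omega\mapsto\rho(\omega H)$ is a sum of derivatives, so it has zero mean. By \eqref{eq:polar}, $\rho$ has zero $\mu_0$-integral over $\{|w|\le2\}$. This set differs from $\cB$ by a set of measure $O(\eps)$, and $d\mu/d\mu_0=1+O(\eps)$. Since $\rho=O(\eps)$, the second claim follows.
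\end{proof}

\begin{prop}\label{prop:ricc}
For $T>0$, the function $S_T=\int_0^T\rho\circ\phi_t\,dt$ satisfies
\[
\|S_T\|^2_{L^2(\cB,\mu)}\le C(\eps^2+T^2\eps^3).
\]
\end{prop}

\begin{proof}
Since $g$ has no conjugate points, Green's construction~\cite{Gr} gives a measurable field $U(w)$ of $g$-symmetric endomorphisms, bounded on $\cB$, which solves
\[
U'+U^2+R^g(\cdot,w)w=0
\]
along every geodesic. Primes denote $g$-covariant derivatives along the flow, and $U(w)w=0$. The geodesics of $g$ in $\cB$ have $g_0$-acceleration $O(\eps)$, and $e$ is $g_0$-parallel. Hence $e'=O(\eps)$. By Lemma~\ref{lem:rho}, the bounded function $f=g(Ue,e)$ satisfies
\begin{equation}\label{eq:f}
f'=-\rho+r,\qquad r=-|Ue|_g^2+2g(Ue,e')+O(\eps^2).
\end{equation}
We integrate over $\cB$. The left-hand side gives zero by invariance of $\mu$, so Lemma~\ref{lem:rho} yields
\[
\|Ue\|_{L^2}^2\le C\eps\|Ue\|_{L^2}+C\eps^2 .
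\]
Therefore $\|Ue\|_{L^2}\le C\eps$, and consequently $\|f\|_{L^2}\le C\eps$ and $\|r\|_{L^1}\le C\eps^2$.

Integrating \eqref{eq:f} in time gives $S_T=(f-f\circ\phi_T)+\int_0^Tr\circ\phi_t\,dt$. We multiply by $S_T$, integrate, and use $|S_T|\le CT\eps$:
\[
\|S_T\|_{L^2}^2\le C\eps\|S_T\|_{L^2}+C\,T\eps\cdot T\eps^2 .
\]
This proves the claim.
\end{proof}

\subsection{Return to the Flats}

Two geodesics of $g$ and $g_0$ with the same initial velocity may separate exponentially fast. To transfer Proposition~\ref{prop:ricc} to the flow $\phi^0_t$ of $g_0$, we match geodesics by their endpoints instead.

\begin{prop}\label{prop:shadow}
Let $T=\eps^{-1/4}$ and $S^0_T=\int_0^T\rho\circ\phi_t^0\,dt$. Then $\int_{\{|w|\le1\}}|S_T^0|^2\,d\mu_0\le C\eps^2$.
\end{prop}

\begin{proof}
We lift everything to $X$. Neither metric has conjugate points, so their exponential maps are diffeomorphisms and their geodesics are minimizing. Define a diffeomorphism $\Psi$ of each tangent space by
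\[
\exp^{g_0}_x(T\Psi(w))=\exp^g_x(Tw).
\]
It descends to $TM$. Comparing the two distances shows that $\Psi^{-1}\{|w|\le1\}\subset\cB$. Fix $w\in\cB$, and let $\gamma,\gamma_0:[0,T]\to X$ be the geodesics of $g$ and $g_0$ with initial velocities $w$ and $\Psi(w)$.

\smallskip
\emph{The two geodesics are close.} Let $\Delta(t)$ be the $g_0$-distance between $\gamma(t)$ and $\gamma_0(t)$. Let $\tilde\gamma$ be the $g_0$-geodesic tangent to $\gamma$ at time $t$. For $|s|\le1$, the points $\gamma(t+s)$ and $\tilde\gamma(t+s)$ are at distance $O(\eps s^2)$. The distance between $\tilde\gamma$ and $\gamma_0$ is convex, since $g_0$ has nonpositive curvature. Hence
\[
\Delta(t+s)+\Delta(t-s)-2\Delta(t)\ge-C\eps s^2 .
\]
As $\Delta(0)=\Delta(T)=0$, we get $\Delta\le C\eps T^2$. It follows that $\tilde\gamma$ and $\gamma_0$ are $C\eps T^2$-close at time $t$ and at one of the times $t\pm1$. Geodesics of $X$ depend smoothly on their endpoints, uniformly by homogeneity, so
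\begin{equation}\label{eq:close}
\operatorname{dist}_{TX}(\dot\gamma(t),\dot\gamma_0(t))\le C\eps T^2,\qquad 0\le t\le T.
\end{equation}
Since $\rho$ is $C\eps$-Lipschitz,
\begin{equation}\label{eq:diff}
|S^0_T(\Psi(w))-S_T(w)|\le C\eps^2T^3=C\eps^{5/4}.
\end{equation}

\emph{The Jacobian of $\Psi$ is bounded above.} Up to a factor $1+O(\eps)$, it equals $\det A(T)/\det A_0(T)$. Here $A$ and $A_0$ are the Jacobi tensors along $\gamma$ and $\gamma_0$, in parallel orthonormal frames, which vanish at $0$ and have derivative $I$ there.

The curvature tensor of $g_0$ is parallel. So the Jacobi operator along $\gamma_0$ is a constant matrix $R_*$, with eigenvalues $-\lambda_j\le0$. In a $g_0$-parallel frame along $\gamma$, the components of $\dot\gamma$, and those of a $g$-parallel frame, vary by $O(\eps T)$. Also $R^g-R^{g_0}=O(\eps)$, and $w-\Psi(w)=O(\eps T^2)$ by \eqref{eq:close}. Choosing the initial frames $O(\eps)$-close, we conclude that the Jacobi operator of $g$ along $\gamma$ is at least $R_*-\eta I$, with $\eta=C\eps T^2$. The comparison theorem for matrix Riccati equations~\cite{EH}, applied to $A'A^{-1}$, now gives
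\[
\det A(T)\le\prod_j\frac{\sinh(T\sqrt{\lambda_j+\eta})}{\sqrt{\lambda_j+\eta}}\le e^{nT\sqrt\eta}\prod_j\frac{\sinh(T\sqrt{\lambda_j})}{\sqrt{\lambda_j}}=e^{nT\sqrt\eta}\det A_0(T).
\]
The second inequality holds because $x\mapsto\log(\sinh x/x)$ is $1$-Lipschitz. Our choice of $T$ gives $T\sqrt\eta\le C$.

\smallskip
Changing variables and using \eqref{eq:diff} and Proposition~\ref{prop:ricc}, we obtain
\[
\int_{\{|w|\le1\}}|S_T^0|^2d\mu_0\le C\int_\cB|S_T^0\circ\Psi|^2d\mu\le C(\eps^2+T^2\eps^3+\eps^{5/2})\le C\eps^2.\qedhere
\]
\end{proof}

\subsection{Averaging over the Directions}

\begin{proof}[Proof of Theorem~\ref{th:super}]
Let $\hat\rho(H,\xi)$ be the transform of $\omega\mapsto\rho(\omega H)$. It is a polynomial in $H$ of bounded degree, and
\begin{equation}\label{eq:equator}
\hat\rho(H,\xi)=\tfrac12\ip{\nabla p_i(H)}\xi^2\,\hat h(\xi)(H,H)\qquad\text{if }H\perp\xi .
\end{equation}
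The transform of $\omega\mapsto S_T^0(\omega H)$ is $\hat\rho(H,\xi)$ multiplied by $\int_0^Te^{\sqrt{-1}\,t\ip\xi H}dt$. This factor has modulus at least $T/2$ when $|\ip\xi H|\le1/T$. Also $|J|\ge cJ^2$ on the unit ball. Thus \eqref{eq:polar}, \eqref{eq:spec} and Proposition~\ref{prop:shadow} give
\begin{equation}\label{eq:slab}
T^2\int_\fa\int_{\{|H|\le1,\ |\ip\xi H|\le1/T\}}|J(H)\hat\rho(H,\xi)|^2\,dH\,d\sigma(\xi)\le C\eps^2 .
\end{equation}

For $\xi\ne0$, the inner domain contains the cylinder whose base is the ball of radius $1/2$ in $\xi^\perp$ and whose half-height is $1/(2T(1+|\xi|))$. On a cylinder, the mean square of a polynomial of bounded degree is at least a constant times the square of its supremum. The constant does not depend on the height, by affine invariance. Summing over coordinates extends this to $\ell^2$-valued polynomials. So the inner integral in \eqref{eq:slab} is at least
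\[
\frac{c}{T(1+|\xi|)}\sup_{H\perp\xi,\ |H|\le1}|J(H)\hat\rho(H,\xi)|^2 ,
\]
where we passed from radius $1/2$ to radius $1$ by homogeneity. We insert \eqref{eq:equator} and sum over $i$, noting that $Q(H,0)=0$:
\[
\int_\fa\sup_{H\perp\xi,\ |H|\le1}|Q(H,\xi)\hat h(\xi)(H,H)|^2\,\frac{d\sigma(\xi)}{1+|\xi|}\le\frac{C\eps^2}T=C\eps^{9/4}.
\]
The expression inside the supremum is homogeneous of degree $m-2$ in $H$ before squaring. If $|a|,|b|\le1$, then $H_{ab}(\xi)\perp\xi$ and $|H_{ab}(\xi)|\le2|\xi|$. Hence
\[
\int_\fa(1+|\xi|)^{-2m}|\hat D_{ab}|^2d\sigma\le C\eps^{9/4}.
\]
On the other hand, $\|h\|_{C^{18m}}\le1$ and \eqref{eq:spec} give
\[
\int_\fa(1+|\xi|)^{34m}|\hat D_{ab}|^2d\sigma\le C .
\]
H\"older's inequality with weights $17/18$ and $1/18$ yields $\|D_{ab}h\|_{L^2}^2\le C\eps^{17/8}$.
\end{proof}

\section{The Linearized Problem}\label{sec:lin}

We say that $h$ is \emph{normalized} if $\dv h=0$ and $\int_M\tr h=0$.

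\begin{theo}\label{th:lin}
There is $C>0$ such that $\|h\|_{H^m}\le C\|Dh\|$ for every normalized $h\in H^m$.
\end{theo}

We prove that $D$ is elliptic on divergence-free tensors, and then that it has no normalized kernel.

\subsection{Ellipticity}

For fixed $\omega$, the function $(\kappa,a,b)\mapsto D_{ab}h(\omega\kappa)$ on $K\times\fa\times\fa$ depends linearly on the value of $\nabla^mh$ at the point $\omega K$. We may therefore view $D$ as a differential operator of order $m$ on $M$, with values in a vector bundle of finite rank, and $\|Dh\|$ as the $L^2$ norm of $Dh$.

\begin{prop}\label{prop:ell}
The operator $h\mapsto(Dh,\nabla^{m-1}\dv h)$ has injective principal symbol.
\end{prop}

\begin{proof}
Let $\xi\in\fp\setminus\{0\}$, and let $\eta$ be a symmetric form on $\fp$ annihilated by the symbol at $\xi$. The second component gives $\eta(\xi,\cdot)=0$.

Let $w\in\xi^\perp$ be regular, and suppose that the projection $\xi'$ of $\xi$ on $\fa_w$ is not zero. After conjugating by $K$ we may assume $\fa_w=\fa$. For $a=\xi'/|\xi'|^2$ and $b=w$ we have $H_{ab}(\xi')=w$. So the symbol of $D$ gives $Q(w,\xi')\,\eta(w,w)=0$, and \eqref{eq:Q} implies $\eta(w,w)=0$. By Lemma~\ref{lem:alg}, such vectors $w$ are dense in $\xi^\perp$. Hence $\eta$ vanishes on $\xi^\perp$, and $\eta=0$.
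\end{proof}

\subsection{The Cell Problem}

We use two published results. Let $Z$ be the centralizer of $\fa$ in $K$.

\smallskip
\noindent{\bf Cocycle rigidity}~\cite[Theorem~2.9]{KS}. Every smooth real cocycle over the Weyl chamber flow, that is, the action of $\fa$ on $\Omega/Z$, is smoothly cohomologous to a constant cocycle. In differential form: if $\theta(c)$, $c\in\fa$, are smooth functions on $\Omega/Z$, linear in $c$, with $\partial_{c'}\theta(c)=\partial_c\theta(c')$, then
\begin{equation}\label{eq:KS}
\theta(c)=\partial_c\beta+\E\,\theta(c)
\end{equation}
for a smooth function $\beta$. By ergodicity, $\beta$ is unique if we require $\E\beta=0$.

\smallskip
\noindent{\bf Contraction inequality}~\cite[Lemma~5.1]{PSU}. Let $\cX$ be the geodesic vector field on the unit tangent bundle of a closed nonpositively curved manifold of dimension at least four. If a smooth function $u_j$ is a spherical harmonic of degree $j\ge1$ on each fibre, then $\cX u_j=\cX_+u_j+\cX_-u_j$, with terms of degrees $j+1$ and $j-1$, and
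\begin{equation}\label{eq:PSU}
\|\cX_-u_j\|_{L^2}\le\|\cX_+u_j\|_{L^2}.
\end{equation}

\begin{prop}\label{prop:ker}
If $h$ is smooth and normalized and $Dh=0$, then $h=0$.
\end{prop}

\begin{proof}
\emph{Step 1: the linearized curvature vanishes.} Take $a,b\in\fa$ such that $c_\alpha=\alpha(b)a-\alpha(a)b\ne0$ for every root $\alpha$. Such pairs are dense, since $k\ge2$. We have $\alpha(H_{ab}(\xi))=\ip\xi{c_\alpha}$. By \eqref{eq:Q}, the equation $D_{ab}h=0$ implies that the spectral measure of $\cK_{ab}h$ is carried by the hyperplanes $c_\alpha^\perp$. The spectral subspace of $c_\alpha^\perp$ consists of the functions invariant under $\exp(\R c_\alpha)$, which are constant by Moore's theorem. Since $\cK_{ab}h$ has zero mean, it vanishes. By density this holds for all $a,b$. An algebraic curvature tensor is determined by its sectional values, so
\begin{equation}\label{eq:SV}
\partial_a\partial_ch_{bc'}+\partial_b\partial_{c'}h_{ac}-\partial_a\partial_{c'}h_{bc}-\partial_b\partial_ch_{ac'}=0\qquad\text{for all }a,b,c,c'\in\fa .
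\end{equation}

\emph{Step 2: a stationary corrector.} The functions $h_{ab}$ are $Z$-invariant. By \eqref{eq:SV}, we can apply \eqref{eq:KS} to $\theta(c)=\partial_ah_{bc}-\partial_bh_{ac}$, which has zero mean. We obtain smooth functions $\chi_{ab}$ of zero mean with
\[
\partial_c\chi_{ab}=\partial_ah_{bc}-\partial_bh_{ac}.
\]
By uniqueness they are bilinear and antisymmetric in $a,b$. The last identity gives
\[
\partial_{c'}\chi_{ac}-\partial_c\chi_{ac'}=\partial_{c'}h_{ac}-\partial_ch_{ac'} .
\]
So \eqref{eq:KS} also applies to $\theta(c)=h_{ac}-\chi_{ac}$. There are smooth functions $\beta_a$ of zero mean, linear in $a$, such that
\[
h_{ac}-\chi_{ac}=\partial_c\beta_a+\E\,h_{ac}.
\]
The effective form $w\mapsto\E\,h(\omega w,\omega w)$ is $K$-invariant on $\fp$. By irreducibility it is a multiple of $|w|^2$, and it vanishes because $\int_M\tr h=0$. Taking $a=c=H$, we get
\begin{equation}\label{eq:cell}
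\partial_H\beta_H=h_{HH},\qquad H\in\fa .
\end{equation}

\emph{Step 3: the corrector descends to $TM$.} Write $w\in\fp$ as $w=\Ad(\kappa)H$, with $\kappa\in K$ and $H\in\fa$, and set $u(\omega,w)=\beta_H(\omega\kappa)$. By \eqref{eq:cell},
\[
\partial_wu(\cdot,w)=h(\omega w,\omega w),\qquad\E\,u(\cdot,w)=0 .
\]
For $w\ne0$, Moore's theorem shows that this problem has at most one solution. Hence $u$ does not depend on the choice of $(\kappa,H)$, it is odd in $w$, and it defines a function on $TM$. The function $u$ and all its derivatives in $\omega$ are jointly continuous in $(\omega,w)$. Indeed, they are continuous in $(\omega,\kappa,H)$, and $(\kappa,H)\mapsto\Ad(\kappa)H$ is a proper surjection. On the unit tangent bundle, $\cX u=h(w,w)$.

\smallskip
\emph{Step 4: conclusion.} Expand $u=\sum_{j\text{ odd}}u_j$ in spherical harmonics on the fibres. The $u_j$ are smooth. The horizontal gradient $\nabla^{\rm hor}$ is given by the derivatives in $\omega$ along an orthonormal basis of $\fp$, at fixed $w$, so it commutes with the expansion. Therefore
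\[
\sum_j\|\cX_+u_j\|^2\le\sum_j\|\nabla^{\rm hor}u_j\|^2=\|\nabla^{\rm hor}u\|^2<\infty .
\]
Since $\cX u$ has only components of degrees $0$ and $2$, we have $\cX_+u_j+\cX_-u_{j+2}=0$ for $j\ge3$. By \eqref{eq:PSU}, the sequence $\|\cX_+u_j\|$, for odd $j\ge3$, is nondecreasing. It tends to zero, so it vanishes. Applying \eqref{eq:PSU} again gives $\cX_-u_3=0$.

We conclude that $h(w,w)=\cX u_1$. Thus $h$ is the symmetrized covariant derivative of a one-form. Such tensors are $L^2$-orthogonal to divergence-free ones, so $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lin}]
By Proposition~\ref{prop:ell} and the standard estimate for operators with injective symbol,
\[
\|h\|_{H^m}\le C(\|Dh\|+\|h\|_{L^2})\qquad\text{whenever }\dv h=0 .
\]
Suppose the theorem fails. Then there are normalized $h_l$ with $\|h_l\|_{H^m}=1$ and $\|Dh_l\|\to0$. By Rellich's theorem and the estimate above, a subsequence converges in $H^m$ to a normalized $h\neq0$ with $Dh=0$. This $h$ is smooth by elliptic regularity, contradicting Proposition~\ref{prop:ker}.
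\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of the Main Theorem]
Let $N=\max\{18m,\,34(n+3)\}$ and $N_0=N+3$. Let $g$ have no conjugate points and satisfy $\|g-g_0\|_{C^{N_0}}<\delta$. By Lemma~\ref{lem:gauge}, there are $\lambda>0$ and a diffeomorphism $\phi$ such that
\[
h=\lambda\phi^*g-g_0
\]
is normalized, and $\|h\|_{C^N}$ is as small as we wish if $\delta$ is small. The metric $g_0+h$ has no conjugate points. We lift $h$ to a fixed finite cover of the form $\Gamma\backslash X$, where these properties persist.

Let $\eps=\|h\|_{C^3}$. Theorems~\ref{th:super} and~\ref{th:lin} give $\|h\|_{L^2}\le C\eps^{17/16}$. By Sobolev embedding and interpolation, using $(n+3)/N\le1/34$ and $\|h\|_{C^N}\le1$,
\[
\eps\le C\|h\|_{H^{n+3}}\le C\|h\|_{L^2}^{33/34}\|h\|_{H^N}^{1/34}\le C\eps^{33/32}.
\]
The constant depends only on $(M,g_0)$. For small $\delta$ this forces $\eps=0$, that is, $\lambda\phi^*g=g_0$. Finally, $\phi$ is an isometry between smooth metrics, so it is smooth.
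\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:path}]
The metrics homothetic to $g_0$ form an open subset of the space in question, by the Main Theorem applied to each of them. A limit of such metrics has nonpositive curvature, so it is homothetic to $g_0$ by the Gromov--Eberlein theorem. The subset is therefore also closed.
\end{proof}

\appendix

\section{Stationary Ergodic Metrics without Conjugate Points}\label{app:hopf}

In Section~\ref{sec:curv} the flats of $g_0$ need not be totally geodesic for $g$, so the absence of conjugate points is not inherited by the stationary family. When the family itself has no conjugate points, its stable-like norm yields rigidity without any smallness assumption.

\begin{theo}\label{th:hopf}
Let $\Z^k$ act ergodically on a probability space $(\Omega,\Pb)$ by measure-preserving maps $\tau_z$. Let $g_\omega$ be a measurable family of smooth metrics on $\R^k$, uniformly equivalent to the Euclidean one, with $g_{\tau_z\omega}=g_\omega(\cdot+z)$. If $g_\omega$ has no conjugate points almost surely, then it is flat almost surely.
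\end{theo}

\begin{proof}
By~\cite[Theorem~4.1 and Appendix~B]{PS}, there is a deterministic norm $\|\cdot\|$ on $\R^k$ such that, almost surely, $d_\omega(0,y)/\|y\|\to1$ as $|y|\to\infty$. Let $\Sigma$ be the quotient by $\Z^k$ of the set of triples $(\omega,x,v)$, where $v$ is a $g_\omega$-unit vector at $x$. The product of $\Pb$ with the Liouville measure induces, after normalization, a probability measure on $\Sigma$ invariant under the geodesic flow. Let $\E$ be its expectation and $\mathcal I$ the invariant $\sigma$-algebra. By Birkhoff's theorem,
\[
R:=\lim_{t\to\infty}\gamma(t)/t=\E[v\mid\mathcal I]
\]
exists almost everywhere. All geodesics are minimizing, so $\|R\|=1$.

\smallskip
\emph{An upper bound.} Let $L$ be a linear form of dual norm one and let $0<\lambda<1$. The function
\[
B^\lambda(x)=\sup_y\{\lambda L(y)-d_\omega(x,y)\}
\]
is almost surely finite and $1$-Lipschitz for $g_\omega$. The difference $B^\lambda-\lambda L$ is stationary, so it defines a finite function on $\Sigma$. The time average of its derivative along the flow therefore vanishes, which means that $\E[dB^\lambda(v)\mid\mathcal I]=\lambda L(R)$. Averaging over unit spheres gives $\E[dB^\lambda(v)^2]\le1/k$. With $q(L)=\E[L(R)^2]$, we obtain
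\begin{equation}\label{eq:BI}
0\le\E\big[(dB^\lambda(v)-\lambda L(R))^2\big]\le1/k-\lambda^2q(L).
\end{equation}
In particular $q(L)\le1/k$.

\smallskip
\emph{Equality holds.} Let $V$ be the span of the support of the law of $R$, and let $|\cdot|_q$ be the Euclidean norm on $V$ dual to $q$. Then $\E|R|_q^2=\dim V\le k$. For each value of $R$, choose $L_R$ of dual norm one with $L_R(R)=1$. The Cauchy--Schwarz inequality gives
\[
1\le q(L_R)\,|R|_q^2\le|R|_q^2/k .
\]
Hence $V=\R^k$ and equality holds almost surely. So $q(L_R)=1/k$, and $L_R$ is proportional to the form $q$-dual to $R$. We can therefore choose a basis $L_1,\dots,L_k$ of forms of dual norm one with $q(L_i)=1/k$.

\smallskip
\emph{Flatness.} For $L=L_i$, \eqref{eq:BI} shows that $dB^\lambda(v)\to L_i(R)$ in $L^2(\Sigma)$ as $\lambda\to1$. Along a subsequence, and for almost every $\omega$, the forms $dB^\lambda$ converge in $L^2_{\rm loc}$ to the differential of a Lipschitz function $F_i$, with $dF_i(v)=L_i(R)$ almost everywhere. Since $R$ is flow-invariant, $F_i$ is affine along almost every geodesic, and by continuity along all of them. At a point $x$ of differentiability, $F_i\circ\exp_x$ is then affine. So $F_i$ is smooth and has parallel gradient.

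The matrix $g_\omega(\nabla F_i,\nabla F_j)$ is constant in $x$ and stationary, hence deterministic. It equals $k\,\E[L_i(R)L_j(R)]$, which is invertible. Thus $g_\omega$ has a parallel frame and is flat.
\end{proof}

\section{Auxiliary Results}\label{app:aux}

The first lemma is a form of Ebin's slice theorem~\cite{Ebin}; see also~\cite{CDS,GL}.

\begin{lem}\label{lem:gauge}
Let $(M,g_0)$ be as in the Main Theorem and let $N\ge2$. If $g$ is close enough to $g_0$ in $C^{N+3}$, there are $\lambda>0$ and a $C^{N+1}$ diffeomorphism $\phi$ such that $h=\lambda\phi^*g-g_0$ is normalized. Moreover, $\|h\|_{C^N}\to0$ as $\|g-g_0\|_{C^{N+3}}\to0$.
\end{lem}

\begin{proof}
For a vector field $V$ let $\phi_V(x)=\exp_x^{g_0}V(x)$. Near $(0,g_0)$, the map $(V,g)\mapsto\dv(\phi_V^*g)$ is of class $C^1$ from $C^{N+1,1/2}\times C^{N+3}$ to $C^{N-1,1/2}$. Its derivative in $V$ at $(0,g_0)$ is $V\mapsto\dv(\mathcal L_Vg_0)$. This operator is elliptic and self-adjoint. Its kernel consists of Killing fields, which vanish because $g_0$ has negative Ricci curvature. So it is invertible, and the implicit function theorem gives a small $V$ with $\dv(\phi_V^*g)=0$. We take $\phi=\phi_V$ and choose $\lambda$, which is close to $1$, so that $\int_M\tr h=0$. Since $\dv g_0=0$, we have $\dv h=0$.
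\end{proof}

\begin{lem}\label{lem:alg}
For every $\xi\in\fp\setminus\{0\}$, the regular vectors $w\in\xi^\perp$ such that $\fa_w\not\subset\xi^\perp$ are dense in $\xi^\perp$.
\end{lem}

\begin{proof}
Regular vectors are open and dense in $\xi^\perp$, since the others have codimension at least two in $\fp$. If the claim fails, the polynomials $w\mapsto\ip{\nabla p_i(w)}\xi$ vanish on an open subset of $\xi^\perp$, hence on all of it. By \eqref{eq:chev},
\begin{equation}\label{eq:all}
\fa_w\subset\xi^\perp\qquad\text{for every regular }w\in\xi^\perp .
\end{equation}

Take such a $w$ and conjugate so that $\fa_w=\fa$. Write $\xi=\sum_{\alpha>0}\xi_\alpha$ with $\xi_\alpha\in\fp_\alpha$. The functional $Y\mapsto\ip{[Y,w]}\xi$ on $\fk$ is not zero, because $[w,\xi]\ne0$. If $Y$ lies in its kernel, the implicit function theorem gives a curve $\kappa_t$ in $K$, starting at the identity with velocity $Y$, such that $\Ad(\kappa_t)w\in\xi^\perp$. By \eqref{eq:all}, $\Ad(\kappa_t)\fa\subset\xi^\perp$. Differentiating, we get $\ip{[Y,H]}\xi=0$ for all $H\in\fa$.

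It follows that $[H,\xi]$ is a multiple of $[w,\xi]$ for every $H\in\fa$. The $\fk_\alpha$-component of $[H,\xi]$ is $\alpha(H)$ times a fixed vector, which is nonzero when $\xi_\alpha\ne0$. So all roots with $\xi_\alpha\ne0$ are proportional. In other words, $\xi$ belongs to one of the spaces
\[
V_\alpha=\bigoplus_{\alpha'>0,\ \alpha'\in\R\alpha}\fp_{\alpha'} ,
\]
any two of which are equal or orthogonal. The same conclusion holds, with the corresponding root spaces, for every maximal abelian subspace contained in $\xi^\perp$.

Let $\xi\in V_\alpha$. The root system is irreducible of rank at least two, so some positive root $\beta$ is neither proportional nor orthogonal to $\alpha$. Take $Y\in\fk_\beta\setminus\{0\}$ and $\kappa_t=\exp(tY)$. Then $\Ad(\kappa_t)$ fixes $\ker\beta\subset\fa$ and rotates the remaining direction of $\fa$ in a plane contained in $\fa\oplus\fp_\beta$. For some $t_0$ it preserves $\fa$ and acts on it as the reflection $s_\beta$.

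In particular $\Ad(\kappa_t)\fa\subset\fa\oplus\fp_\beta\subset\xi^\perp$ for all $t$. By the previous paragraph, the continuous curve of nonzero vectors $\Ad(\kappa_t^{-1})\xi$ stays in the union of the spaces $V_{\alpha'}$. By connectedness it stays in $V_\alpha$. At time $t_0$ it lies in $V_{s_\beta\alpha}$. Hence $s_\beta\alpha$ is proportional to $\alpha$, contrary to the choice of $\beta$.
\end{proof}

\end{document}
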